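\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{mthm}{Theorem}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}

\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\gro}[3]{\langle #1,#2\rangle_{#3}}
\newcommand{\st}[1]{[#1]^\infty}
\newcommand{\free}[1]{\mathbf F_{#1}}
\newcommand{\burn}[2]{\mathbf B_{#1}(#2)}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Asymptotics of the growth rate of periodic quotients\\ of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
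Let $G$ be a non-elementary hyperbolic group, possibly with torsion.
We show that the exponential growth rate of $G/G^n$ has an asymptotic expansion to every exponential order, as $n$ tends to infinity among the multiples of a suitable integer, or among the odd integers if $G$ is torsion-free.
For free Burnside groups we compute the first term, with no arithmetic condition on the exponent.
\end{abstract}

\tableofcontents

\section*{Introduction}

\paragraph{}
Given a group $G$, let $G^n$ be the subgroup generated by its $n$-th powers.
The \emph{periodic quotient} $G/G^n$ of the free group $\free k$ is the free Burnside group $\burn kn$.
W.~Burnside asked in 1902 whether this group is always finite \cite{Bur02}.
For $k\geq 2$ and $n$ large it is infinite, by P.S.~Novikov and S.I.~Adian when $n$ is odd \cite{NA68}, and by S.V.~Ivanov and I.G.~Lysenok when $n$ is even \cite{Iva94,Lys96}.
For a non-elementary hyperbolic group $G$, the quotient $G/G^n$ is infinite if $G$ is torsion-free and $n$ is large and odd \cite{Ols91}, or if $n$ is large and suitably divisible \cite{IO96}.

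\paragraph{}
Fix a finite generating set $A$ of $G$.
The \emph{(exponential) growth rate} of a quotient $K$ of $G$ is
\[
\lambda(K)=\lim_{r\to\infty}\sqrt[r]{|B_K(r)|},
\]
where $B_K(r)$ is the ball of radius $r$ for the image of $A$.
We put $\lambda=\lambda(G)$.
Adian proved that free Burnside groups of large odd exponent grow exponentially \cite{Adi79}.
In the other direction, growth tightness gives $\lambda(G/G^n)<\lambda$ \cite{AL02}.
R.~Coulon showed that the difference tends to zero.

\begin{mthm}[Coulon \cite{Cou13}]
\label{th:coulon}
Let $G$ be non-elementary, torsion-free and hyperbolic.
As $n$ odd tends to infinity, $\lambda-\lambda(G/G^n)=O(1/n)$.
If $G$ is free with basis $A$, this difference is $O(\lambda^{-n/2})$.
\end{mthm}

Convergence results are also known for small cancellation quotients \cite{Ers04} and for quotients of acylindrically hyperbolic groups by a high power \cite{DY26}.
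Lower bounds that are uniform in the generating set of $G/G^n$ are given in \cite{CS22}.

\paragraph{}
We replace the upper bound of Theorem~\ref{th:coulon} by a complete asymptotic expansion, and we allow torsion and even exponents.
Let $\st g=\lim|g^e|/e$ be the stable translation length of $g$, and let $\tau$ be its least positive value on $G$.
A \emph{quasi-polynomial} is a function of $n$ which is polynomial on each residue class modulo some integer.

\begin{mthm}
\label{th:main}
Let $G$ be a non-elementary hyperbolic group and $A$ a finite generating set.
There is an integer $p\geq1$ with the following property.
Call $n$ \emph{admissible} if $p$ divides $n$, or if $G$ is torsion-free and $n$ is odd.
There are rational numbers $\tau/2=s_1<s_2<\cdots$ tending to infinity, and quasi-polynomials $P_1,P_2,\dots$ with real algebraic coefficients, such that for every $J$,
\[
\lambda(G/G^n)=\lambda-\sum_{j=1}^J P_j(n)\lambda^{-s_jn}+o\left(\lambda^{-s_Jn}\right)
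\]
as $n$ admissible tends to infinity.
Moreover $P_1$ is periodic and positive.
\end{mthm}

In particular $\lambda^{\tau n/2}\left(\lambda-\lambda(G/G^n)\right)$ has a positive algebraic limit along each admissible residue class modulo some integer.
Each term of the expansion depends on finitely many relations only.
To state this, let $G_{n,\ell}$ be the quotient of $G$ by the $n$-th powers of the elements $g$ with $0<\st g<\ell$.
These elements form finitely many conjugacy classes.

\begin{mthm}
\label{th:local}
For every $\ell>0$, as $n$ admissible tends to infinity,
\[
0\leq\lambda(G_{n,\ell})-\lambda(G/G^n)=O\left(\lambda^{-\ell n/2}\right).
\]
\end{mthm}

For free Burnside groups the first terms are explicit, and the leading one is valid for all exponents.

\begin{mthm}
\label{th:free}
Let $k\geq2$, let $A$ be a basis of $\free k$, and let $\lambda=2k-1$.
Put $c_n=(2k-2)\sqrt{2k-1}$ if $n$ is odd and $c_n=(2k-2)k$ if $n$ is even.
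As $n$ tends to infinity through all integers,
\[
\lambda(\burn kn)=\lambda-c_n\lambda^{-n/2}\left(1+O\left(\lambda^{-n/128}\right)\right).
\]
If $n$ is odd or divisible by $128$, then
\[
\lambda(\burn kn)=\lambda-c_n\lambda^{-n/2}-\frac{c_n^2}{2\lambda}\,n\lambda^{-n}+O\left(\lambda^{-n}\right).
\]
\end{mthm}

\paragraph{Remarks :}
By Theorem~\ref{th:free}, the coefficients in Theorem~\ref{th:main} can depend on the residue of $n$ and can have positive degree.
With torsion some divisibility condition is necessary, since the periodic quotient of $\Z/2\Z*\Z/3\Z$ is trivial for $n$ prime to $6$.
For torsion-free groups and even exponents not divisible by $p$, we only obtain the first formula of Theorem~\ref{th:free}.
We do not claim that the expansion converges.

\paragraph{}
Let us outline the proof.
We first study the \emph{fillings} $K_n$, obtained from $G$ by killing finitely many $n$-th powers (Section~\ref{sec:fillings}).
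Their normal forms are recognized by an automaton that does not depend on $n$.
Consequently, along an arithmetic progression $n=r+2Qm$, the number $1/\lambda(K_n)$ is a root of $\Pi(z,z^m)$ for a fixed polynomial $\Pi$.
W.~Floyd found such equations for planar Coxeter groups \cite{Flo92}.
Puiseux's theorem then gives an expansion of $\lambda(K_n)$.

\paragraph{}
It remains to control the infinitely many other relations.
As in \cite{Adi79,Cou13} we count words without large powers, but we do it in $K_n$ rather than in $G$.
Our words are products of blocks whose length $R$ is exponential in $n$.
Losing a factor $n^C$ in each block then changes the growth rate by only $O(\ln n/R)$ (Section~\ref{sec:powers}).
Hence a crude injectivity criterion is enough.
We prove one for odd and even exponents at once (Section~\ref{sec:periodic}), from the geometric construction of periodic quotients due to T.~Delzant, M.~Gromov and Coulon \cite{DG08,Cou14,Cou18b}.

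\section{Hyperbolic geometry}
\label{sec:hyp}

\paragraph{}
We use freely tree approximation, projections on quasi-convex sets and the stability of (local) quasi-geodesics \cite{CDP90,BH99}.
Distances are written $|x-y|$, and $\gro xyz=\frac12(|x-z|+|y-z|-|x-y|)$.
A space is $\delta$-hyperbolic if $\gro xyt\geq\min\{\gro xzt,\gro zyt\}-\delta$ for all $x,y,z,t$.
In such a space,
\begin{equation}
\label{eq:close}
|z-z'|\leq\big||x-z|-|x-z'|\big|+2\max\{\gro xyz,\gro xy{z'}\}+2\delta .
\end{equation}
A sequence $x_0,\dots,x_k$ is \emph{$D$-aligned} if $\gro{x_i}{x_l}{x_j}\leq D$ whenever $i\leq j\leq l$.
An edge path is $D$-aligned if its sequence of vertices is.

\begin{lemm}
\label{lem:order}
Let $(x_j)$ and $(y_t)$ be $D$-aligned sequences with $x_0=y_0$.
Assume that every $x_j$ is within $D$ of some $y_t$.
Then there are $0=t_0\leq t_1\leq\cdots$ such that $|x_j-y_{t_j}|\leq5D$.
\end{lemm}

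\begin{proof}
Choose $t'_j$ with $|x_j-y_{t'_j}|\leq D$ and $t'_0=0$, and put $t_j=\max_{i\leq j}t'_i$.
If $t_j=t'_i$ with $i\leq j$, then $|x_i-x_j|=\gro{x_0}{x_j}{x_i}+\gro{x_0}{x_i}{x_j}\leq D+3D$.
\end{proof}

\begin{lemm}
\label{lem:concat}
In a $\delta$-hyperbolic Cayley graph, let $f_1,f_2,f_3$ have length at least $D'=2D+6\delta+1$.
Assume that $\gro{f_i}{f_j}1\leq D$ and $\gro{f_i^{-1}}{f_j^{-1}}1\leq D$ for $i\neq j$.
The elements of length at least $D'$ can be split into three classes with the following property.
If $x_1,x_2,\dots$ lie in the $i$-th class, then
\[
1,\ x_1,\ x_1f_i,\ x_1f_ix_2,\ x_1f_ix_2f_i,\ \dots
\]
is $(D+3\delta)$-aligned, and terms that are $j$ steps apart are at distance at least $j$.
\end{lemm}

\begin{proof}
Given $x$, each of the inequalities $\gro{x^{-1}}{f_i}1\leq D+\delta$ and $\gro x{f_i^{-1}}1\leq D+\delta$ fails for at most one $i$.
Put $x$ in a class $i$ for which both hold.
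The conclusion is then the local-to-global lemma for broken geodesics \cite[Lemma~1]{AL06}.
\end{proof}

\begin{prop}[Kapovich--Rafi {\cite[Prop.~2.5]{KR14}}]
\label{prop:KR}
Let $\Gamma'$ be obtained by adding edges to a $\delta$-hyperbolic graph $\Gamma$.
Assume that every geodesic of $\Gamma$ joining the ends of an edge of $\Gamma'$ has diameter at most $M$ in $\Gamma'$.
Then $\Gamma'$ is hyperbolic and the geodesics of $\Gamma$ are Hausdorff close in $\Gamma'$ to geodesics with the same ends, with constants depending only on $\delta$ and $M$.
\end{prop}

In particular a $D$-aligned sequence of $\Gamma$ is $D'$-aligned in $\Gamma'$, where $D'$ depends only on $\delta$, $M$ and $D$.

\paragraph{}
From now on $G$ is a non-elementary hyperbolic group and $X$ is its Cayley graph for $A$.
We may assume that $A=A^{-1}$ and $1\notin A$.
The word length of $g$ is $|g|$.
The next lemma is a form of the classical rationality of stable lengths \cite{Del96}.

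\begin{lemm}
\label{lem:periodic}
Let $h\in G$ have infinite order and let $c,c'\in G$.
The sequence $|ch^ec'|-e\st h$, $e\in\N$, is eventually periodic.
\end{lemm}

\begin{proof}
The sequence $1,c,ch,\dots,ch^e,ch^ec'$ is $D$-aligned, with $D$ independent of $e$.
By Lemma~\ref{lem:order} there is a ball $B\ni c'$ centred at $1$, independent of $e$, such that a geodesic from $1$ to $ch^ec'$ meets the sets $ch^jB$ in order.
Define $u_e\colon B\to\N$ by $u_0(d)=|cd|$ and
\[
u_{e+1}(d')=\min_{d\in B}\left\{u_e(d)+|d^{-1}hd'|\right\}.
\]
Then $|ch^ec'|=u_e(c')$.
Since $|u_e(d)-u_e(1)|\leq|d|$, the functions $u_e-u_e(1)$ lie in a finite set.
Hence for some $Q\geq1$ the difference $u_{e+Q}-u_e$ is eventually a fixed constant, which must be $Q\st h$.
\end{proof}

\paragraph{}
For Theorem~\ref{th:free} we need slightly more general quotients.
We fix a normal subgroup $H$ of finite index in $G$ and study $G/H^n$.
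An exponent $n$ is now \emph{admissible} if $H$ is torsion-free and $n$ is odd, or if $n$ is a multiple of the integer $p$ of Theorem~\ref{th:sequence}.
We take $p$ divisible by $(M!)^2$, where $M$ is the largest order of a finite subgroup of $H$.

Let $E$ be a maximal infinite elementary subgroup of $G$, and let $E^+$ be the subgroup fixing its two ends.
Write $E^+\cap H=F\rtimes\langle h\rangle$ with $F$ finite.
Such an element $h$ is called \emph{primitive}.
As $h^{M!}$ centralizes $F$, we have $(fh^j)^n=h^{jn}$ for all $f\in F$, $j\in\Z$ and $n$ admissible.
Thus $\langle h^n\rangle$ is normal in $E$, and it contains the $n$-th power of every infinite order element of $E\cap H$.

\section{Growth of fillings}
\label{sec:fillings}

\paragraph{}
Let $\mathcal E=(E_i)$ be a finite, possibly empty, family of pairwise non-conjugate maximal infinite elementary subgroups of $G$.
Choose primitive elements $h_i\in E_i$ and put $\tau_i=\st{h_i}$.
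The corresponding \emph{filling} is $K_n=G/N_n$, where $N_n$ is the normal closure of the elements $h_i^n$.
We write $X_n$ for its Cayley graph with respect to $A$, $|\cdot|_n$ for its word length and $S_n(R)$ for its sphere of radius $R$.

\paragraph{Notation :}
The exponent $n$ is always admissible and sufficiently large.
The letter $C$ denotes constants that may change from line to line.
They may depend on $G,A,H,\mathcal E$, but never on $n$.

\subsection{Lifting geodesics}

Consider the alphabets
\[
\mathcal A=A\sqcup\bigsqcup_i\left(E_i\setminus\{1\}\right),\qquad
\mathcal A_n=A\sqcup\bigsqcup_i\left(E_i/\langle h_i^n\rangle\setminus\{1\}\right).
\]
A letter coming from $E_i$ has \emph{index} $i$; the letters of $A$ have no index.
A letter $b\in\mathcal A_n$ of index $i$ is a coset, whose elements are its \emph{lifts} $\tilde b\in\mathcal A$.
A letter of $A$ is its own lift.
Words are lifted letter by letter.

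Let $\hat X$ and $\hat X_n$ be the Cayley graphs of $(G,\mathcal A)$ and $(K_n,\mathcal A_n)$, with word lengths $\|\cdot\|$ and $\|\cdot\|_n$.
Every lift of a geodesic word is geodesic.
The alphabet $\mathcal A_n$ has at most $Cn$ letters, and a letter of index $i$ has a lift with $|\tilde b|\leq n\tau_i/2+C$.

For a coset $Y=yE_i$, let $d_Y(g,g')$ be the distance in $X$ between nearest point projections of $g$ and $g'$ on $Y$.
A \emph{$Y$-edge} is an edge of $\hat X$ of index $i$ with its ends in $Y$.
The group $G$ is hyperbolic relative to $\mathcal E$ \cite{Osi06b}.
We use the following consequences.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} The graph $\hat X$ is hyperbolic and the action of $G$ on it is non-elementary \cite{Osi06,Osi06b}. The geodesics of $X$ are $C$-aligned in $\hat X$ (Proposition~\ref{prop:KR}).
\item\label{R2} If $d_Y(g,g')>C$, every geodesic of $\hat X$ from $g$ to $g'$ has a $Y$-edge \cite[Section~1]{Sis13}.
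\item\label{R3} The vertices of a geodesic of $\hat X$ are $C$-close in $X$ to any geodesic of $X$ with the same ends \cite[Lemma~8.8]{Hru10}. In particular they are $C$-aligned in $X$.
\item\label{R4} Let $\gamma,\gamma'$ be $(1,2)$-quasi-geodesic edge paths of $\hat X$ with the same ends, each having at most one $Y$-edge for every $Y$. Every vertex of $\gamma$ is $C$-close in $X$ to a vertex of $\gamma'$. If $\gamma$ has a $Y$-edge whose ends are more than $C$ apart in $X$, then $\gamma'$ has a $Y$-edge, and the corresponding ends of these edges are $C$-close in $X$ \cite[Prop.~3.15 and Th.~3.23]{Osi06}.
\end{enumerate}

For $Y=yE_i$ put $N_Y=y\langle h_i^n\rangle y^{-1}$.
Every $N_Y$-orbit in $Y$ comes within $n\tau_i/2+C$ of every point of $Y$.
When $d_Y(g,g')$ is large, a geodesic from $g$ to $g'$ passes near both projections.
Hence there is a constant $C_0$ such that
\begin{equation}
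\label{eq:shorten}
d_Y(g,g')>n\tau_i/2+C_0\ \Longrightarrow\ |g-ug'|<|g-g'|-2\ \text{ for some }u\in N_Y.
\end{equation}
Call $g\in G$ \emph{short} if $|g|\leq|g|_n+2$.
In this case $d_Y(1,g)\leq n\tau_i/2+C_0$ for every $Y=yE_i$, and the subwords of a geodesic word for $g$ represent short elements.

\begin{lemm}
\label{lem:green}
If $g\neq g'$ have the same image in $K_n$, then $d_Y(g,g')\geq0.9\,n\tau_i$ for some coset $Y=yE_i$.
\end{lemm}

\begin{proof}
Fix words $W_i$ representing the $h_i$, and let $\mathcal R_n$ be the set of cyclic permutations of the words $W_i^{\pm n}$.
These are quasi-geodesic, with constants independent of $n$.
Let $\epsilon>0$.
Suppose that two paths labelled in $\mathcal R_n$ have initial segments with $\epsilon$-close ends.
If these segments are longer than some $C(\epsilon)$, they follow the same coset $Y$ in the same direction, so the two paths define the same generator of $N_Y$.
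Thus the $\epsilon$-pieces of $\mathcal R_n$ have bounded length.
For large $n$, the set $\mathcal R_n$ therefore satisfies Ol'shanski\u\i's small cancellation condition with ratio $\mu=1/300$.

For a suitable $\epsilon$ independent of $n$, the Greendlinger lemma applies (\cite[Lemma~6.6]{Ols93}, see also \cite[Lemma~4.4]{Osi10}).
It says that a geodesic from $g$ to $g'$ passes within $\epsilon$ of both ends of a path labelled by a subword of a relator, of relative length at least $1-23\mu>0.92$.
\end{proof}

The next lemma is in the spirit of the lifting of polygons in \cite{DHS21}.

\begin{lemm}
\label{lem:lift}
\begin{enumerate}
\item Let $w_1,w_2,w_3$ be words over $\mathcal A_n$, each geodesic or a single letter. If $w_1w_2w_3$ is trivial in $K_n$, it has a lift which is trivial in $G$.
\item If $g$ is short, every geodesic word over $\mathcal A_n$ representing its image has a lift representing $g$. In particular $\|g\|_n=\|g\|$.
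\end{enumerate}
\end{lemm}

\begin{proof}
Suppose that a lift, read as a path from $1$ to $g'$, has a $Y$-edge.
By changing the lift of this letter, we can replace $g'$ by any element of $N_Yg'$.

(i) Choose a lift whose endpoint $g'$ is closest to $1$ in $X$.
If $g'\neq1$, then $d_Y(1,g')\geq0.9\,n\tau_i$ for some $Y=yE_i$.
The three lifted sides are geodesics of $\hat X$, so by \ref{R2} one of them has a $Y$-edge.
Then (\ref{eq:shorten}) contradicts our choice.

(ii) Choose a lift whose endpoint $g'$ is closest to $g$.
If $g'\neq g$, then $d_Y(g,g')\geq0.9\,n\tau_i$ for some $Y=yE_i$.
As $g$ is short, $d_Y(1,g')\geq0.3\,n\tau_i$.
So the lift has a $Y$-edge, and we get the same contradiction.
\end{proof}

\begin{coro}
\label{cor:uniform}
The graph $\hat X_n$ is $C$-hyperbolic, and the geodesics of $X_n$ are $C$-aligned in it.
The vertices of a geodesic of $\hat X_n$ are $C$-close in $X_n$ to any geodesic of $X_n$ with the same ends.
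For a fixed $g\in G$, we have $\|g\|_n=\|g\|$ when $n$ is large.
\end{coro}

\begin{proof}
Geodesic triangles lift to $\hat X$, hence are uniformly slim.
The subwords of a geodesic word of $X_n$ are short, so the next two claims follow from Lemma~\ref{lem:lift}(ii), \ref{R1} and \ref{R3}.
A fixed element is eventually short by Lemma~\ref{lem:green}.
\end{proof}

\subsection{Comparing growth rates}

The estimates of this section lose powers of $n$, which will be removed in Corollary~\ref{cor:sharp}.
Fix an order on $A$.
For $x\in K_n$, let $\sigma_x$ be the lexicographically least geodesic word over $A$ representing $x$.
The set of these \emph{lexicographic geodesics} is closed under taking prefixes.
If $K_n$ is infinite, submultiplicativity gives $|S_n(R)|\geq\lambda(K_n)^R$.
We need a version of Coornaert's reverse inequality \cite{Coo93} with a control on the constant.

\begin{lemm}
\label{lem:blocks}
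There is $1\leq\alpha_n\leq n^C$ such that $|S_n(R)|\leq\alpha_n\lambda(K_n)^R$ for all $R\in\N$.
Moreover, for $R\geq n^2$ there are a word $f$ of length $R'-R\leq C$ and a set $V\subset\{\sigma_xf\mid x\in S_n(R)\}$ with $|V|\geq|S_n(R)|/\alpha_n$, such that for every $k$:
\begin{enumerate}
\item the map $V^k\to K_n$ is one-to-one;
\item every word of $V^k$ labels a $C$-aligned path of $\hat X_n$;
\item every subword $v$ of such a word has at most $(|v|_n+C)R'$ letters.
\end{enumerate}
The constants do not depend on $R$ or $k$.
\end{lemm}

\begin{proof}
Let $f_1,f_2,f_3\in G$ be large fixed powers of three independent loxodromic isometries of $\hat X$.
By Corollary~\ref{cor:uniform}, Lemma~\ref{lem:concat} applies to them in $\hat X_n$, with constants independent of $n$.
Remove from $S_n(R)$ the elements with $\|x\|_n<D'$.
There are at most $n^C$ of them, and none if $R\geq n^2$.
Let $P$ be the largest of the three classes in what remains, and let $f$ be a fixed word for the corresponding $f_i$.
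Products of words $\sigma_xf$ with $x\in P$ satisfy (ii), by Lemma~\ref{lem:concat} and Corollary~\ref{cor:uniform}.
A subword containing $j$ whole factors has $\|v\|_n\geq j-C$, which gives (iii).

Suppose that $x_1f\cdots x_kf=x'_1f\cdots x'_kf$ in $K_n$, where $x_j,x'_j\in P$ and, say, $\|x_1\|_n\leq\|x'_1\|_n$.
Some vertex $y$ of $\sigma_{x'_1}$ has $\|y\|_n=\|x_1\|_n$.
By (ii) and (\ref{eq:close}), it is within a constant $C_1$ of $x_1$ in $\hat X_n$.

For distinct $x,x'\in P$, draw an arrow from $x'$ to $x$ if $x$ is within $C_1$ of a vertex of $\sigma_{x'}$ in $\hat X_n$.
Since $|x|_n=R$, this vertex is among the last $Cn$ ones.
So at most $n^C$ arrows leave $x'$, and this graph can be properly coloured with $2n^C+1$ colours.
Let $V$ correspond to the largest colour class.
Within this class the above equality forces $x_1=x'_1$, and (i) follows by induction.
Finally (i) gives $|V|\leq\lambda(K_n)^{R'}$, whence the bound on $|S_n(R)|$ for every $R$.
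\end{proof}

\begin{lemm}
\label{lem:compare}
Let $\mathcal E\subset\mathcal E'$ be two families, with fillings $K_n$ and $K'_n$.
Assume that $\tau_i\geq\ell>0$ for all $E_i\in\mathcal E'\setminus\mathcal E$.
Then $0\leq\lambda(K_n)-\lambda(K'_n)\leq n^C\lambda^{-\ell n/2}$, where $C$ may depend on $\mathcal E'$.
\end{lemm}

\begin{proof}
Call $x\in S_n(R)$ \emph{bad} if $\sigma_x$ is not a lexicographic geodesic of $K'_n$.
In this case, let $w$ be the shortest prefix of $\sigma_x$ which is not one.
Let $w'$ be the lexicographic geodesic of $K'_n$ with the same value as $w$.
The elements $g,g'\in G$ represented by $w,w'$ are short for $\mathcal E'$.
They are distinct in $K_n$, since $w$ is a lexicographic geodesic there.

By Lemma~\ref{lem:lift}(ii) for $\mathcal E'$, they are represented by two lifts of one geodesic word.
So some letter of index $i$, with $E_i\notin\mathcal E$, has received two different lifts $\tilde b$ and $\tilde b'$.
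Hence $|\tilde b|+|\tilde b'|\geq n\tau_i$.
By \ref{R3} and Lemma~\ref{lem:order}, a subword of $w$ represents $c\tilde bc'$ with $|c|,|c'|\leq C$.
This element is short, so $|\tilde b|\leq n\tau_i/2+C$.
The same holds for $\tilde b'$, and therefore $\big||\tilde b|-n\tau_i/2\big|\leq C$.

Thus $\sigma_x$ has a subword of length at least $\ell n/2-C$ representing one of at most $C$ elements of $G$.
By Lemma~\ref{lem:blocks}, the number of bad elements is at most $C_1R\alpha_n^2\lambda(K_n)^{R-\ell n/2}$ for some constant $C_1$.

Assume for the moment that $\lambda(K_n)\to\lambda$, and take $R=\lfloor\lambda(K_n)^{\ell n/2}/(2C_1\alpha_n^2)\rfloor$.
At least $\lambda(K_n)^R/2$ elements of $S_n(R)$ are not bad, and they embed in the sphere of radius $R$ of $K'_n$.
Lemma~\ref{lem:blocks} for $K'_n$ gives $\lambda(K_n)^R\leq n^C\lambda(K'_n)^R$, so
\[
\lambda(K_n)-\lambda(K'_n)\leq n^C\lambda(K_n)^{-\ell n/2}.
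\]
This applies when $\mathcal E$ is empty.
Hence the growth rate of every filling tends to $\lambda$ exponentially fast.
Our assumption therefore always holds, and $\lambda(K_n)^n\sim\lambda^n$.
\end{proof}

The opposite estimate is a quantitative form of the insertion argument used for growth tightness \cite{AL02}.

\begin{lemm}
\label{lem:gap}
For every $E_i\in\mathcal E$ we have $\lambda-\lambda(K_n)\geq\lambda^{-\tau_in/2}/(Cn)$.
\end{lemm}

\begin{proof}
Let $W\subset G$ consist of one shortest preimage of each element of $K_n$.
Fix three distinct cosets $a_jE_i$ and put $f_j=a_jh_i^ea_j^{-1}$, where $e=\lfloor n/2\rfloor+e_0$.
Lemma~\ref{lem:concat} applies to these elements in $X$, with constants independent of $e$.
Let $M=\max|f_j|$.
Discard the elements of $W$ of length less than $D'$.
Split the others into at most $CM$ parts, so that the elements of a part lie in the same class, have the same length modulo $M$, and are more than $C_1$ apart.
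Here $C_1$ and $e_0$ are large constants.

Let $W'$ be a part and $f$ the corresponding $f_j$.
We claim that $(g_1,\dots,g_k)\mapsto g_1f\cdots g_kf$ is one-to-one on $W'^k$.
Suppose that $g_1f\cdots g_kf=g'_1f\cdots g'_kf$ with $|g_1|\leq|g'_1|$.
If the lengths are equal, then (\ref{eq:close}) gives $|g_1-g'_1|\leq C_1$, so $g_1=g'_1$ and we proceed by induction.
Otherwise $|g'_1|\geq|g_1|+M\geq|g_1f|$, and (\ref{eq:close}) yields
\[
|g'_1|\geq|g_1|+|f|+|g_1f-g'_1|-C,
\]
with $C$ independent of $e_0$.
But $f$ has the same image in $K_n$ as $a_jh_i^{e-n}a_j^{-1}$, which is shorter by at least $(2e_0-1)\tau_i-C$.
For large $e_0$ this contradicts $g'_1\in W$, and the claim is proved.

For $0<z<1/\lambda$ and every $k$ we get $\big(\sum_{g\in W'}z^{|g|+M}\big)^k\leq\sum_{g\in G}z^{|g|}<\infty$.
Hence $\sum_{g\in W'}\lambda^{-|g|}\leq\lambda^M$.
Summing over the parts,
\[
\sum_{R\geq0}\left(\frac{\lambda(K_n)}\lambda\right)^R\leq\sum_{g\in W}\lambda^{-|g|}\leq CM\lambda^M .
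\]
The lemma follows since $M\leq\tau_in/2+C$.
\end{proof}

\subsection{Types of letters}

We now compute the growth series of all the $K_n$ with a single automaton.
The construction adapts those of Cannon \cite{Can84} and Neumann--Shapiro \cite{NS95}; see \cite{AC16} for relatively hyperbolic groups.

Let $B$ be a ball of $G$ centred at $1$, and let $w=b_1\cdots b_k$ be a word over $\mathcal A_n$.
A \emph{chain} of $w$ is a choice of lifts $\tilde b_j$ and of elements $c_0=1,c_1,\dots,c_k$ of $B$.
Its \emph{links} are the elements $l_j=c_{j-1}^{-1}\tilde b_jc_j$.
It is \emph{closed} if $c_k=1$.

\begin{lemm}
\label{lem:chains}
One can choose $B$, independently of $n$, so that the following holds.
\begin{enumerate}
\item Assume that $b_1\cdots b_{k-1}$ is geodesic and that $b_{k-1},b_k$ do not share an index. Then $\|w\|_n$ is the minimum of $\sum\|l_j\|$ over the closed chains.
\item If $w$ is geodesic, then $|w|_n$ is the minimum of $\sum|l_j|$ over the closed chains.
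\item If $w$ and $b'_1\cdots b'_k$ are geodesic and equal in $K_n$, then $w$ has a closed chain in which each $l_j$ is a lift of $b'_j$.
\end{enumerate}
\end{lemm}

\begin{proof}
The product of the links of a closed chain maps to $w$.
So in (i) and (ii) it suffices to find a chain achieving equality.

(i) By Lemma~\ref{lem:lift}(i), a lift of $w$, with vertices $x_0,\dots,x_k$, has the same ends as a geodesic $\gamma'$ of $\hat X$ of length $\|w\|_n$.
This lift is a $(1,2)$-quasi-geodesic.
If its $j$-th and $k$-th edges were both $Y$-edges, with $j<k$, then $x_{j-1},x_{k-1}\in Y$ would force $j=k-1$, which is excluded.
So \ref{R4} applies.
By \ref{R3} and Lemma~\ref{lem:order}, $\gamma'$ meets the sets $x_0B,\dots,x_{k-1}B$ in order.
Cutting it at these points gives the chain.

(ii) Let $g$ be a shortest preimage of $w$.
Lift $w$ to a path ending at $g$, and cut in the same way a geodesic of $X$ from $1$ to $g$.

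(iii) Lift the two words to geodesics with the same ends and with vertices $(x_j)$, $(y_j)$.
We must bound $|x_j-y_j|$.
Call $t$ \emph{long} if the ends of the $t$-th edge of one of the two paths are more than $C$ apart in $X$.
Then both paths have a $Y$-edge for the same $Y$.
As they are geodesic, these edges occur at the same position $t$.
So $|x_{t-1}-y_{t-1}|$ and $|x_t-y_t|$ are at most $C$.

Now $x_j$ is $C$-close to some $y_{j'}$, and $|j-j'|\leq C$.
If no long position separates $j$ from $j'$, then $|x_j-y_j|\leq C+C^2$.
Otherwise, following both paths from $j$ to the nearest long position gives $|x_j-y_j|\leq C+2C^2$.
\end{proof}

Fix an ordered transversal of $\langle h_i\rangle$ in each $E_i$.
A letter of index $i$ is the class of a unique $h_i^ef$, with $0\leq e<n$ and $f$ in this transversal.
We order $\mathcal A_n$ by putting $A$ first, and then lexicographically by $(i,e,f)$.
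The \emph{weight} of a letter is $\omega(b)=\min_{\tilde b}|\tilde b|$.

\begin{defi}
The \emph{type} of a letter $b\in\mathcal A_n$ consists of
\begin{itemize}
\item its index, if it has one;
\item the functions on $B^2$ given by $\xi_b(c,c')=\min_{\tilde b}|c^{-1}\tilde bc'|-\omega(b)$ and $\hat\xi_b(c,c')=\min_{\tilde b}\|c^{-1}\tilde bc'\|$;
\item the set $O_b$ of pairs $(c,c')\in B^2$ such that some $c^{-1}\tilde bc'$ is a lift of a letter;
\item the set $O^-_b$ of those $c'\in B$ such that some $\tilde bc'$ is a lift of a letter smaller than $b$.
\end{itemize}
\end{defi}

The two functions are integer valued and bounded by $|c|+|c'|+1$ in absolute value.
So the types range over a finite set independent of $n$.

\begin{lemm}
\label{lem:types}
Let $Q$ be a sufficiently divisible multiple of $p$, and fix an admissible class $n=r+2Qm$, $m\in\N$.
For large $m$, the set of types that occur does not depend on $m$.
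For each type $t$ there is $Z_t\in\Q(z)[y]$, whose coefficients have no pole in $(0,1)$, such that for large $m$,
\[
\sum_{b\text{ of type }t}z^{\omega(b)}=Z_t(z,z^m).
\]
\end{lemm}

\begin{proof}
Let $M$ be a large constant.
Say that two integers are \emph{alike} if they are congruent modulo $Q$ and are either equal, or both at least $M$, or both at most $-M$.
Let $b$ be the class of $h_i^ef$.
We claim that the type of $b$ and the number $\omega(b)-\tau_i\min\{e,n-e\}$ depend only on $i$, on $f$, and on the classes of $e$, $n-e$ and $n-2e$ for this relation.

The minima defining $\omega(b)$ and $\xi_b$ are reached at $h_i^ef$ or $h_i^{e-n}f$.
By Lemma~\ref{lem:periodic} they have the form
\[
\min\left\{e\tau_i+\chi^+(e),\ (n-e)\tau_i+\chi^-(n-e)\right\},
\]
where $\chi^\pm$ are eventually periodic and independent of $n$.
This proves the claim for $\omega(b)$ and $\xi_b$.

If a lift $\tilde b$ is long enough, then \ref{R2} shows that
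\begin{equation}
\label{eq:long}
\|c^{-1}\tilde bc'\|=d(c,E_i)+1+d(c',E_i),
\end{equation}
the distances being measured in $\hat X$.
This equals $1$ only when $c,c'\in E_i$.
In that case $c^{-1}\tilde bc'$ lies in $E_i$, and it is too long to lie in $A$ or in another $E_j$.

Suppose that $e,n-e\geq M$.
Then (\ref{eq:long}) holds for all lifts, so it determines $\hat\xi_b$, and $O_b=(B\cap E_i)^2$.
For $c'\in B\cap E_i$ write $fc'=h_i^{e'}f'$.
The comparison of $(e+e',f')$ with $(e,f)$ does not depend on $e$ or $n$, and neither does $O_b^-$.

Suppose that $e<M$ or $n-e<M$.
Then one lift is bounded and determined by our data.
The others satisfy (\ref{eq:long}) and add nothing to $O_b$ or $O^-_b$.
The order between letters with given bounded lifts does not depend on $n$.
This proves the claim, and shows also that the type of a letter of $A$ is constant.

For given $i$ and $f$, the range of $e$ thus splits into a fixed number of pieces, each with a type independent of $m$.
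These pieces are single values at a fixed distance from $0$, $Qm$ or $n$, and arithmetic progressions of difference $Q$ joining such values.
We may assume that $Q\tau_i\in\N$.
With $y=z^m$, a single value contributes $z^a$ or $z^ay^{Q\tau_i}$.
A progression contributes $(z^a-z^{a'}y^{Q\tau_i})/(1-z^{Q\tau_i})$.
Here $a$ and $a'$ are integers independent of $m$.
\end{proof}

\begin{prop}
\label{prop:poly}
For each such class there is a non-zero polynomial $\Pi\in\Z[z,y]$ such that, for large $m$, the number $z_n=1/\lambda(K_n)$ is the smallest root of $\Pi(z,z^m)$ in $(0,1)$.
\end{prop}

\begin{proof}
A word over $\mathcal A_n$ is \emph{normal} if it is the lexicographically least geodesic word for its value.
Prefixes of normal words are normal.
For a word $w$ and $c\in B$, let $\phi_w(c)$ and $\psi_w(c)$ be the minima of $\sum|l_j|$ and $\sum\|l_j\|$ over the chains ending with $c$.
Then
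\begin{align*}
\phi_{wb}(c')&=\omega(b)+\min_{c\in B}\{\phi_w(c)+\xi_b(c,c')\},\\
\psi_{wb}(c')&=\min_{c\in B}\{\psi_w(c)+\hat\xi_b(c,c')\}.
\end{align*}
Define $J_w\subset B$ to be empty for the empty word, and put
\[
J_{wb}=O_b^-\cup\{c'\mid(c,c')\in O_b\text{ for some }c\in J_w\}.
\]
If $c\in J_w$, then $wc$ is represented in $K_n$ by a word of the same length as $w$ and smaller than $w$.
Conversely, if $w$ is geodesic but not normal, then $1\in J_w$.
To see this, apply Lemma~\ref{lem:chains}(iii) to $w$ and its normal form, with their common prefix removed.

The \emph{state} of $w$ consists of $\phi_w-\phi_w(1)$, $\psi_w-\psi_w(1)$, $J_w$ and the index of its last letter.
For non-empty $w$, the two functions are bounded in absolute value by the radius of $B$.
So there are finitely many states.
The state of $wb$ is determined by the state $\theta$ of $w$ and the type $t$ of $b$.

Let $w$ be normal.
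By Lemma~\ref{lem:chains}, $wb$ is normal if and only if
\begin{itemize}
\item $b$ does not share an index with the last letter of $w$,
\item $\psi_{wb}(1)=\psi_w(1)+1$, and
\item $1\notin J_{wb}$.
\end{itemize}
These conditions depend only on $(\theta,t)$.
When they hold,
\[
|wb|_n-|w|_n=\phi_{wb}(1)-\phi_w(1)=\omega(b)+k(\theta,t)
\]
for some integer $k(\theta,t)$.
None of these rules involves $n$.
Hence the set $\Theta$ of states of normal words does not depend on $m$.

Let $\mathcal M(z,y)$ be the matrix indexed by $\Theta$ whose $(\theta,\theta')$ entry is $\sum_tZ_t(z,y)z^{k(\theta,t)}$.
The sum is over the types allowed after $\theta$ that lead to $\theta'$.
For $z\in(0,1)$ the matrix $\mathcal M(z,z^m)$ is non-negative, and
\[
\sum_{x\in K_n}z^{|x|_n}=\sum_{j\geq0}\ \sum_{\theta\in\Theta}\left(\mathcal M(z,z^m)^j\right)_{\theta_0,\theta},
\]
where $\theta_0$ is the state of the empty word.
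Every state is accessible from $\theta_0$, so this series converges exactly when the spectral radius of $\mathcal M(z,z^m)$ is less than $1$.
It converges for $z<z_n$ and diverges at $z_n$.
By continuity and the Perron--Frobenius theorem, $z_n$ is the smallest zero of $\det(I-\mathcal M(z,z^m))$ in $(0,1)$.
It remains to clear denominators.
\end{proof}

\subsection{The asymptotic expansion}

\begin{prop}
\label{prop:expansion}
For each class $n=r+2Qm$ as above, there are an integer $d\geq1$ and a convergent series $\Phi(u)=\sum_{j\geq1}\Phi_ju^j$ with real algebraic coefficients such that, for large $m$,
\[
\lambda(K_n)=\lambda-\sum_{j\geq1}p_j(m)\lambda^{-jm/d}.
\]
Here $p_j(m)$ is the coefficient of $u^{j-1}$ in $\frac\lambda j\Phi'(u)e^{(jm/d-1)\Phi(u)}$.
It is a polynomial in $m$ with real algebraic coefficients, and $|p_j(m)|\leq(Cm)^j$.
\end{prop}

\begin{proof}
Dividing $\Pi$ by a power of $y$, we may assume that $\Pi(z,0)$ is not the zero polynomial.
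By Lemma~\ref{lem:compare}, $(z_n,z_n^m)$ tends to $(1/\lambda,0)$.
So $\Pi(1/\lambda,0)=0$, and $\lambda$ is algebraic.

Let $I$ be a small open interval around $1/\lambda$.
By Puiseux's theorem, for small $y>0$ the smallest root of $\Pi(\cdot,y)$ in $I$ is given by a convergent series $\zeta(y)$ in some $y^{1/d}$.
It has real algebraic coefficients, and $\zeta(0)=1/\lambda$.
The function $\zeta(z^m)-z$ is positive at the left end of $I$ and non-positive at $z_n$.
Its zeros are roots of $\Pi(z,z^m)$, so the minimality of $z_n$ gives $z_n=\zeta(z_n^m)$.

Write $\zeta(y)=\lambda^{-1}e^{\Phi(y^{1/d})}$, $u=z_n^{m/d}$ and $q=\lambda^{-m/d}$.
Then
\[
u=q\,e^{m\Phi(u)/d}\quad\text{and}\quad\lambda(K_n)=\lambda e^{-\Phi(u)}.
\]
The function $e^{m\Phi/d}$ is bounded independently of $m$ on the disc of radius $1/m$, whereas $u$ and $q$ are exponentially small.
By Rouch\'e's theorem, $u$ is the only solution of the first equation in this disc.
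Lagrange inversion gives the formula, and Cauchy's inequality gives the bound on $p_j$.
\end{proof}

\begin{coro}
\label{cor:sharp}
In the setting of Lemma~\ref{lem:compare}, along each admissible class modulo some integer, $\lambda(K_n)-\lambda(K'_n)$ is either eventually zero or equivalent to $c\lambda^{-sn}$, with $c>0$ and $s\in\Q$.
In particular it is $O(\lambda^{-\ell n/2})$.
\end{coro}

\begin{proof}
Take the same $Q$ and $d$ for both families, and let $\Phi$ and $\Psi$ be the two series.
If they coincide, so do the growth rates.
Otherwise let $j$ be the first index with $\Phi_j\neq\Psi_j$.
The formula for $p_i$ shows that $p_i(m)-\lambda\Phi_i$ depends on $\Phi$ only through $\Phi_1,\dots,\Phi_{i-1}$.
So the difference is equivalent to $\lambda(\Psi_j-\Phi_j)\lambda^{-jm/d}$.
Lemma~\ref{lem:compare} forces $c>0$ and $s\geq\ell/2$.
\end{proof}

\section{Avoiding large powers}
\label{sec:powers}

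We keep the family $\mathcal E$ and fix $\nu\geq1$.
For each $n$, let $U_n\subset K_n$ be a set of cardinality $e^{o(n)}$ whose elements satisfy $|u|_n=O(n)$.

\begin{defi}
\label{def:square}
A \emph{square} is a word $vv'$ over $A$ such that $v$ and $v'$ have at least $\nu n$ letters each, and $v'\in U_nvU_n$ in $K_n$.
A word is \emph{square-free} if none of its subwords is a square.
\end{defi}

Put $R=\lfloor\lambda^{\nu n/3}\rfloor$ and let $V$ be given by Lemma~\ref{lem:blocks}.
Its elements, called \emph{blocks}, have length $R'$.
Multiplying $\alpha_n$ by a constant, we have $|V|\geq\lambda(K_n)^{R'}/\alpha_n$.
The next proof follows the scheme of Adian's count of aperiodic words \cite{Adi79}.

\begin{prop}
\label{prop:count}
For large $n$ and every $k$, at least $(|V|/2)^k$ words of $V^k$ are square-free.
\end{prop}

\begin{proof}
Let $F_k$ be the number of these words.
We prove by induction that $F_{k+1}\geq F_k|V|/2$.
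Among the $F_k|V|$ extensions of a square-free word by a block, we count those containing a square $vv'$.

The square ends in the last block, which leaves $R'$ positions for its end.
Let $t\geq\nu n$ be the number of letters of $v'$.
Since $|v|_n\leq t+Cn$, Lemma~\ref{lem:blocks}(iii) leaves at most $CtR'$ values for the number of letters of $v$.
Fix these three numbers, and let $d\leq t/R'+2$ be the number of blocks that meet $v'$.

The first $k+1-d$ blocks form a square-free word.
By induction there are at most $(2/|V|)^{d-1}F_k$ choices for it.
The last $d$ blocks form a word $w_1v'w_2$, where $w_1$ is a prefix of a block and $w_2$ is a suffix of a block.
Their lengths add up to $dR'-t$.
By the bound on spheres, the word $w_1$ and the image of $w_2$ in $K_n$ can be chosen in at most $\alpha_n^2\lambda(K_n)^{dR'-t}$ ways.
At this point $v$ is known, so the image of $v'$ takes at most $|U_n|^2$ values.
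The image of $w_1v'w_2$ then determines the last $d$ blocks, by Lemma~\ref{lem:blocks}(i).

As $\lambda(K_n)^{R'}\leq\alpha_n|V|$, the number of extensions containing a square is at most
\[
\frac{F_k|V|}2\cdot CR'^2\alpha_n^2|U_n|^2\sum_{t\geq\nu n}t\,(2\alpha_n)^{t/R'+2}\lambda(K_n)^{-t}.
\]
The factor after $F_k|V|/2$ does not depend on $k$, and it equals $\lambda^{2\nu n/3-\nu n+o(n)}$.
It is therefore less than $1$ for large $n$.
\end{proof}

\section{Growth of periodic quotients}
\label{sec:periodic}

\subsection{An injectivity criterion}

We recall the construction of $H/H^n$ by iterated small cancellation; see \cite{Cou14,Cou18b} for the background.
Below, $O(\delta_1)$ denotes a quantity bounded by an absolute multiple of $\delta_1$.

Let $h$ be a loxodromic isometry of a $\delta_1$-hyperbolic length space $T$, with translation length $[h]=\inf_x|hx-x|$.
Its \emph{cylinder} $Y_h$ is a canonical neighbourhood of the quasi-geodesics joining its fixed points at infinity.
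For $z\in Y_h$ and $j\in\Z$,
\begin{equation}
\label{eq:cyl}
|h^jz-z|=|j|\st h+O(\delta_1),
\end{equation}
and $Y_h$ lies within $[h]+O(\delta_1)$ of the orbit $\langle h\rangle z$.

The \emph{cone-off} of radius $\rho$ of a length space along a family of cylinders is obtained by attaching a hyperbolic cone of radius $\rho$ to each of them.
Its metric between points of the original space is the infimum of the total cost of finite sequences joining them.
A step from $z$ to $z'$ costs $|z-z'|$.
If both points lie in a cylinder $Y$, it may instead cost $\mu(|z-z'|_Y)$, where $|\cdot|_Y$ is the length metric of $Y$ and
\[
\sinh\frac{\mu(t)}2=\sinh\rho\cdot\sin\left(\frac12\min\left\{\pi,\frac t{\sinh\rho}\right\}\right).
\]
The function $\mu$ is concave and non-decreasing, with maximum $2\rho$, and $\mu(t)\sim t$ near $0$.
In particular the distance from $z$ to $z'$ in the cone-off is at least $\mu(|z-z'|)$.
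We write $aT$ for the space $T$ with its metric multiplied by $a$.

\begin{theo}[Delzant--Gromov \cite{DG08}; Coulon {\cite[Section~7.1]{Cou14}, \cite[Section~5]{Cou18b}}]
\label{th:sequence}
There are an integer $p$ and positive numbers $\delta_1,L,\rho,\kappa$, with $\rho/\delta_1$ as large as we wish, having the following property.
Let $a>0$ be small enough, let $n$ be admissible and large enough in terms of $a$, and put $\epsilon=\kappa/\sqrt n$.
Starting from $H_0=H$ and $T_0=aX$, define inductively
\[
H_{k+1}=H_k/M_k,\qquad T_{k+1}=\dot T_k/M_k .
\]
Here $M_k$ is generated by the powers $h^n$, where $h$ runs over the primitive loxodromic elements of $H_k$ with $[h]\leq L$ in $T_k$, and $\dot T_k$ is the cone-off of radius $\rho$ of $\epsilon T_k$ along their cylinders.
Then:
\begin{enumerate}
\item every $T_k$ is a $\delta_1$-hyperbolic length space;
\item for $z\in\epsilon T_k$, the projection $\dot T_k\to T_{k+1}$ is isometric on the ball of radius $\rho/20$ about $z$, and every non-trivial element of $M_k$ moves $z$ by at least $\rho/20$ in $\dot T_k$;
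\item the direct limit of the groups $H_k$ is $H/H^n$.
\end{enumerate}
If $H$ is free, one can take $p=128$.
\end{theo}

This is the sequence produced by the induction step of these papers, when their auxiliary lower bound for the exponent is taken equal to $n$.
The first reference of Coulon treats odd exponents and the second one the multiples of $p$.

\paragraph{}
Fix $\eta\in(0,1)$ with $\mu(10\eta)\geq10\eta(1-\delta_1/\rho)$, and put $\Lambda=\eta/\epsilon$.
Thus $\eta$ does not depend on $a$ or $n$, and $\Lambda$ tends to infinity with $n$.
Let $D$ be a large absolute multiple of $\delta_1$.
It only has to exceed the alignment constants found in Claims~1 and~3 below, which do not depend on it.

\begin{defi}
A pair $(x,y)$ of points of $T_k$ \emph{carries a repetition} if there are $u\in H_k$ and $z_0,\dots,z_9\in T_k$, with $z_{i+2}=uz_i$ and $|z_i-z_{i+1}|\geq\Lambda$, such that $x,z_0,\dots,z_9,y$ is $D$-aligned.
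\end{defi}

For odd exponents, finer criteria than the next one are known \cite{Cou18a}, and they are applied at an intermediate rank in \cite{CS22}.
The following proof uses only Theorem~\ref{th:sequence}.

\begin{prop}
\label{prop:descent}
For large $n$, the following holds for all $k$.
If two distinct points $x,y\in T_k$ carry no repetition, then their images in $T_{k+1}$ are distinct and carry no repetition.
\end{prop}

\begin{proof}
We denote images in $T_{k+1}$ by a bar.
Put $\beta(z)=\gro zyx$, which is a $1$-Lipschitz function on $T_k$.

\paragraph{Claim 1:} $\beta$ varies by at most $10\Lambda$ on each coned cylinder $Y_h$.

Assume the contrary.
Up to inverting $h$, there are $z\in Y_h$ and $z'=h^jz$, with $j>0$, such that $\beta(z')-\beta(z)\geq10\Lambda-L-O(\delta_1)$.
In an approximating tree, $[z,z']$ and $[x,y]$ share a segment of length at least $10\Lambda-L-O(\delta_1)$, with the same orientation.
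By (\ref{eq:cyl}), for $0\leq i\leq j$ the point $h^iz$ is $O(\delta_1)$-close to the point of $[z,z']$ at distance $i\st h$ from $z$.
Choose $e$ with $\Lambda\leq e\st h\leq\Lambda+L$.
Since $\Lambda$ is large, ten points $z_i=h^{i_0+ie}z$ fit along the common segment.
The sequence $x,z_0,\dots,z_9,y$ is $O(\delta_1)$-aligned.
This is a repetition with $u=h^{2e}$, a contradiction.

\paragraph{}
We now work in $\epsilon T_k$ and rescale $\beta$ accordingly.
Let $\gamma$ be a path from $x$ to $y$ of length at most $|x-y|+\epsilon\delta_1$, parametrized by arc length.

\paragraph{Claim 2:} $\bar\gamma$ is a $(\rho/100)$-local $(1,\delta_1)$-quasi-geodesic.

Let $z,z'$ lie in a coned cylinder $Y$, and put $t=|z-z'|_Y$.
By Claim~1 and the concavity of $\mu$,
\[
(1-\delta_1/\rho)\,|\beta(z)-\beta(z')|\leq(1-\delta_1/\rho)\min\{t,10\eta\}\leq\mu(t).
\]
So $(1-\delta_1/\rho)\beta$ is $1$-Lipschitz for the metric of $\dot T_k$.
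Since $|\beta(\gamma(s))-s|\leq\epsilon\delta_1$, the claim holds in $\dot T_k$.
By Theorem~\ref{th:sequence}(ii) it holds in $T_{k+1}$.

\paragraph{}
By stability, $\bar\gamma$ is a global $(2,O(\delta_1))$-quasi-geodesic and is $O(\delta_1)$-aligned.
Moreover any point $z$ lies within $\gro{\bar\gamma(s)}{\bar\gamma(s')}z+O(\delta_1)$ of $\bar\gamma([s,s'])$.
If $\bar x=\bar y$, then $\gamma$ has length $O(\delta_1)$, and Theorem~\ref{th:sequence}(ii) gives $x=y$.
Hence $\bar x\neq\bar y$.

\paragraph{Claim 3:} $(\bar x,\bar y)$ carries no repetition.

Suppose that it carries one, with element $\bar u$.
Its ten points are $O(D)$-close to points $\bar\gamma(s_i)$, where $s_{i+1}\geq s_i+\Lambda-O(D)$.
For each $s\in[s_0,s_7]$ there is $\phi(s)\in[s_2,s_9]$ such that $\bar u\bar\gamma(s)$ is $O(D)$-close to $\bar\gamma(\phi(s))$.
We take $\phi(s_i)=s_{i+2}$.
Choose a preimage $u_s\in H_k$ of $\bar u$ such that $u_s\gamma(s)$ is $O(D)$-close to $\gamma(\phi(s))$ in $\dot T_k$.

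If $|s-s'|\leq\delta_1$, then $|\phi(s)-\phi(s')|=O(D)$, because $\bar\gamma$ is a quasi-geodesic.
Thus $u_s^{-1}u_{s'}\in M_k$ moves $\gamma(s)$ by $O(D)<\rho/20$, and so it is trivial.
Therefore $u=u_s$ does not depend on $s$.
By the lower bound for the cone-off metric, $u\gamma(s_i)$ and $\gamma(s_{i+2})$ are within $D_1$ in $\epsilon T_k$, where $D_1$ does not depend on $n$ or $k$.

The space $\epsilon T_k$ is $\epsilon\delta_1$-hyperbolic.
The paths $u\gamma([s_0,s_7])$ and $\gamma([s_2,s_9])$ are geodesic up to $\epsilon\delta_1$, and their ends are $D_1$-close.
By tree approximation there is a number $t$ such that
\[
|u\gamma(s)-\gamma(s+t)|\leq\epsilon\,O(\delta_1)\qquad\text{for }s_0+D_1+1\leq s\leq s_7-D_1-1 .
\]
The differences $s_{i+2}-s_i-t$ are bounded independently of $n$ and $k$.
Hence $t\geq2\Lambda-C$ and $s_7\geq s_0+3t+\Lambda-C$.

Put $s=s_0+D_1+1$, $z_0=\gamma(s)$, $z_1=\gamma(s+2)$ and $z_{i+2}=uz_i$.
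For $j\leq4$, the points $z_{2j}$ and $z_{2j+1}$ are within $\epsilon\,O(\delta_1)$ of $\gamma(s+jt)$ and $\gamma(s+2+jt)$.
So in $T_k$ the sequence $x,z_0,\dots,z_9,y$ is $O(\delta_1)$-aligned, and $|z_i-z_{i+1}|\geq1/\epsilon\geq\Lambda$.
Thus $(x,y)$ carries a repetition, a contradiction.
\end{proof}

\begin{prop}
\label{prop:deep}
Let $\nu\geq1$.
Every finite family as in Section~\ref{sec:fillings} is contained in a finite family $\mathcal E$ whose fillings satisfy
\[
0\leq\lambda(K_n)-\lambda(G/H^n)=O\left(\lambda^{-\nu n/4}\right).
\]
\end{prop}

\begin{proof}
Apply Theorem~\ref{th:sequence} with a fixed $a\leq\eta/(\nu\kappa^2)$.
Let $\mathcal E$ represent the conjugacy classes of maximal elementary subgroups of $G$ containing a primitive element of translation length at most $L/a$ in $X$.
For small $a$, we may assume that it contains the given family.
We have $M_0=N_n$.
Since $H$ is normal, $G$ acts on $\dot T_0$, so $K_n$ acts on $T_1$.
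We identify $K_n$ with the image in $T_1$ of the vertex set of $X$.

Let $\Gamma_n$ be obtained from $\hat X_n$ by joining any two vertices at distance at most $\sqrt n$ in $X_n$.

\paragraph{Claim 1:} The inclusion $K_n\subset T_1$ induces a quasi-isometry $\Gamma_n\to T_1$, with constants independent of $n$.

The coned cylinders are at Hausdorff distance at most $C$ in $X$ from the cosets $yE_i$, and $a\epsilon\sqrt n=a\kappa$.
So the map is $C$-Lipschitz, and its image is $C$-dense.

Conversely, consider a sequence of total cost $c$ between two vertices of $\epsilon T_0$.
After subdividing, every step of cost more than $\rho/2$ lies in a cylinder.
Such a step corresponds to a path of bounded length in $\Gamma_n$.
The other steps can be gathered in at most $C(c+1)$ packets of consecutive steps, each of cost at most $\rho$.
By the lower bound for the cone-off metric, the ends of a packet are at most $C\sqrt n$ apart in $X$.
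So the two vertices are within $C(c+1)$ in $\Gamma_n$.

\paragraph{}
Let $V$ be the set of blocks of Section~\ref{sec:powers}.
By Corollary~\ref{cor:uniform}, Proposition~\ref{prop:KR} applies to $\hat X_n\subset\Gamma_n$ with constants independent of $n$.
So the paths labelled by words of $V^k$ are $C$-aligned in $\Gamma_n$, hence in $T_1$.
Let $U_n$ be the ball of $\Gamma_n$ about $1$ of a large constant radius.
It has at most $e^{C\sqrt n}$ elements, all with $|u|_n\leq Cn$, as required for Definition~\ref{def:square}.

\paragraph{Claim 2:} The square-free words of $V^k$ have distinct images in $G/H^n$.

Suppose that two distinct words of $V^k$ have the same image.
Their values $x,x'\in K_n$ are distinct, but by Theorem~\ref{th:sequence}(iii) they are identified in some $T_j$.
By Proposition~\ref{prop:descent}, the pair $(x,x')$ carries a repetition $u,z_0,\dots,z_9$ in $T_1$.
We keep only $z_0,z_2,\dots,z_8$.
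By hyperbolicity, $\gro1x{z_4}$ or $\gro1{x'}{z_4}$ is at most $D+\delta_1$.
Up to exchanging $x$ and $x'$, reversing these five points and inverting $u$, we may assume that it is the latter.
Then $1,z_4,z_6,z_8,x'$ is $C$-aligned.

The path from $1$ to $x'$ labelled by our word is $C$-aligned too, and its edges have length at most $a\epsilon$ in $T_1$.
By (\ref{eq:close}), it passes successively through vertices $y_0,y_1,y_2$ that are $C$-close to $z_4,z_6,z_8$.
Let $v$ and $v'$ be the subwords read from $y_0$ to $y_1$ and from $y_1$ to $y_2$.
Since $|y_i-y_{i+1}|\geq2\Lambda-C\geq\Lambda$, each has at least
\[
\frac\Lambda{a\epsilon}=\frac{\eta n}{a\kappa^2}\geq\nu n
\]
letters.
Moreover, in $K_n$,
\[
v'=(y_1^{-1}uy_0)\,v\,(y_1^{-1}u^{-1}y_2).
\]
By Claim~1, the two outer factors lie in $U_n$ if its radius is large enough.
So $vv'$ is a square, which proves the claim.

\paragraph{}
Proposition~\ref{prop:count} now gives
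\[
\lambda(G/H^n)\geq(|V|/2)^{1/R'}\geq\lambda(K_n)(2\alpha_n)^{-1/R'}\geq\lambda(K_n)-C\lambda^{-\nu n/3}\ln n .
\]
The other inequality holds because $G/H^n$ is a quotient of $K_n$.
\end{proof}

\subsection{The general case}

Theorem~\ref{th:local} is the case $H=G$ of the following statement.

\begin{theo}
\label{th:localH}
Let $\ell>0$, and let $K_n$ be the quotient of $G$ by the powers $g^n$, where $g\in H$ and $0<\st g<\ell$.
As $n$ admissible tends to infinity,
\[
0\leq\lambda(K_n)-\lambda(G/H^n)=O\left(\lambda^{-\ell n/2}\right).
\]
\end{theo}

\begin{proof}
By the end of Section~\ref{sec:hyp}, $K_n$ is the filling for a family $\mathcal E$ representing all the maximal elementary subgroups whose primitive elements have stable length less than $\ell$.
Proposition~\ref{prop:deep}, with $\nu\geq2\ell$, provides $\mathcal E'\supset\mathcal E$ such that $\lambda(K'_n)-\lambda(G/H^n)=O(\lambda^{-\ell n/2})$.
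Corollary~\ref{cor:sharp} gives the same bound for $\lambda(K_n)-\lambda(K'_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $H=G$ and $\ell>\tau$.
Apply Proposition~\ref{prop:expansion} to $G_{n,\ell}$ and substitute $m=(n-r)/(2Q)$.
Rational powers of $\lambda$ are algebraic, so Theorem~\ref{th:localH} yields
\[
\lambda(G/G^n)=\lambda-\sum_{0<s<\ell/2}P^{(s)}(n)\lambda^{-sn}+O\left(n^C\lambda^{-\ell n/2}\right).
\]
The sum has finitely many terms, the numbers $s$ are rational, and the $P^{(s)}$ are quasi-polynomials with real algebraic coefficients.
Such an expansion is unique along an arithmetic progression.
Hence, on admissible integers, $P^{(s)}$ does not depend on $\ell>2s$.
Letting $\ell$ tend to infinity gives the expansion; we insert zero terms if only finitely many are non-zero.

It remains to identify the first term.
Compare $G_{n,\ell}$ with $G$, the filling of the empty family.
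By Lemmas~\ref{lem:compare} and~\ref{lem:gap}, the ratio of $\lambda-\lambda(G_{n,\ell})$ to $\lambda^{-\tau n/2}$ lies between $1/(Cn)$ and $n^C$.
By Corollary~\ref{cor:sharp}, it therefore has a positive limit along each class.
Thus $P^{(s)}=0$ for $s<\tau/2$, and $P^{(\tau/2)}$ is periodic and positive.
\end{proof}

\subsection{The case of free groups}

Here $G=\free k$ with its standard generators, and $\lambda=2k-1$.
The subgroups of the next lemma allow us to reach the exponents that are not admissible.
The computation is a variant of one of R.~Fox \cite{Fox53}.

\begin{lemm}
\label{lem:magnus}
Let $q\geq2$ be a power of $2$.
There is a normal subgroup $H$ of finite index in $\free k$, containing $\free k^q$, with the following property.
Its non-trivial elements of stable length at most $q$ are exactly the conjugates of $a^{\pm q}$, where $a$ is a basis element.
\end{lemm}

\begin{proof}
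Consider the free associative algebra over $\Z/2\Z$ on variables $X_a$, one for each basis element, modulo the monomials of degree at least $q$.
Let $H$ be the kernel of the homomorphism $a\mapsto1+X_a$ to its finite group of units.
If $u$ has no constant term, then $(1+u)^q=1+u^q=1$.
So $\free k^q\subset H$.
The lowest term of $(1+X_a)^e-1$ is $X_a^{e'}$, where $e'$ is the largest power of $2$ dividing $e$.
Hence $a^e\in H$ only if $q$ divides $e$.

Let $w=a_1^{e_1}\cdots a_s^{e_s}$ be reduced of length at most $q$, with $s\geq2$ and $a_i\neq a_{i+1}$.
The monomial $X_{a_2}^{e'_2}\cdots X_{a_s}^{e'_s}$ has degree between $1$ and $q-1$.
To obtain it from the product $\prod(1+X_{a_i})^{e_i}$, one must pick the constant term in exactly one factor.
This factor is the first one, since $a_1\neq a_2$.
So its coefficient is $1$, and $w\notin H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:free}]
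Let $K_n$ be the free product of $k$ copies of $\Z/n\Z$.
The growth series of $\Z/n\Z$ is
\[
f_n(z)=\frac{1+z-z^{\lfloor n/2\rfloor+1}-z^{\lceil n/2\rceil}}{1-z},
\]
and that of $K_n$ is $f_n/(k-(k-1)f_n)$.
So $z=1/\lambda(K_n)$ is the positive solution of $f_n(z)=k/(k-1)$.
It tends to $1/\lambda$ and satisfies
\[
\lambda z=1+\theta,\qquad\text{where }\theta=(k-1)\left(z^{\lfloor n/2\rfloor+1}+z^{\lceil n/2\rceil}\right).
\]
In particular $\theta$ is exponentially small.
Replacing $z$ by $1/\lambda$ in the formula for $\theta$ gives $\theta_0=c_n\lambda^{-n/2-1}$.
Hence $\theta=\theta_0+\frac n2\theta_0^2+O(\theta_0^2)$, and
\[
\lambda(K_n)=\frac\lambda{1+\theta}=\lambda-c_n\lambda^{-n/2}-\frac{c_n^2}{2\lambda}\,n\lambda^{-n}+O\left(\lambda^{-n}\right).
\]
If $n$ is odd or divisible by $128$, Theorem~\ref{th:local} with $\ell=2$ gives both formulas.

Otherwise $n=qm$, with $m$ odd and $q\in\{2,4,\dots,64\}$ a power of $2$.
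Let $H$ be given by Lemma~\ref{lem:magnus}.
Then $\free k^n\subset H^m$, so
\[
\lambda(\free k/H^m)\leq\lambda(\burn kn)\leq\lambda(K_n).
\]
Apply Theorem~\ref{th:localH} to $H$, the odd exponent $m$ and $\ell=q+1$.
By Lemma~\ref{lem:magnus}, the filling it involves is the free product $K_n$.
So the outer terms differ by $O(\lambda^{-(q+1)m/2})$.
Since $(q+1)m/2\geq n/2+n/128$, the first formula follows.
\end{proof}

\end{document}
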